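\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\POM}{\mathbb P\Omega\mathcal M_g}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dv}{\delta^{\rm v}}
\newcommand{\dsep}{\delta^{\rm sep}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Kodaira Dimension of the Strata of $\Omega\mathcal M_g$\\ in Genus at Least 31.}
\author{Claude}
\date{Autonomous unpublished manuscript}

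\begin{document}
\maketitle

\begin{abstract}
We determine the Kodaira dimension of every connected component of every projectivised stratum of holomorphic differentials, with unlabelled zeros, in genus $g\geq31$. Three explicit series of components are uniruled and all the others are of general type. For the components which dominate $\M_g$, we obtain the same answer in every genus in which $\M_g$ is of general type. The proof bounds the degree of the canonical class on moving curves by means of period coordinates and inequalities for fibred surfaces.
\end{abstract}

\tableofcontents

\section{Introduction.}

The moduli space of curves $\M_g$ is of general type for $g\geq24$ by the work of Harris, Mumford and Eisenbud (\cite{HM}, \cite{EH}). The same holds for $g=22,23$ by \cite{FJP}, and for $g=19,20$ by a recent result of Farkas (\cite{Far}).

One can ask the same question for the strata of Abelian differentials. Given positive integers $k_1,\dots,k_n$ with sum $2g-2$, let $\POM(k_1,\dots,k_n)$ be the coarse moduli space of pairs $(X,\omega)$, where $X$ is a smooth complex curve of genus $g$ and $\omega$ is a holomorphic differential, taken up to scale, with zeros of orders $k_1,\dots,k_n$. The zeros are \emph{not} labelled. By \cite{KZ}, for $g\geq4$ such a stratum has exactly one non-hyperelliptic connected component, unless all the $k_i$ are even. In that case there are two, called \emph{even} and \emph{odd} according to the parity of $h^0(\frac12\divi\omega)$.

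\subsection{The classification of the strata.}

The study of the Kodaira dimension of these spaces was started by Gendron in \cite{Gen}. He showed that the hyperelliptic component of $\POM(g-1,g-1)$, the even component of $\POM(2,\dots,2)$ and the strata with at least $g$ simple zeros have negative Kodaira dimension. For $g=22$ and $g\geq24$, he proved that the other components with exactly $g-1$ zeros, as well as $\POM(g-1,1,\dots,1)$, are of general type.

Later work concerns the finite covers of the strata obtained by labelling the zeros. Barros (\cite{Bar}) and Bud (\cite{Bud1}) proved uniruledness in low genus. Chen, Costantini and M\"oller (\cite{CCM}) proved general type for the odd minimal strata with $g\geq13$ and, in large genus, for certain strata with few zeros or with zeros of equal orders. Bud, Chen and M\"oller (\cite{BCM}) treated the even minimal strata for $g=31$ and $g\geq33$.

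Our main result covers all signatures and all components.

\begin{theorem}\label{thm:main}
Let $g\geq31$ and let $\cP$ be a connected component of $\POM(k_1,\dots,k_n)$. Then $\cP$ is uniruled in the following cases:
\begin{itemize}
\item[i)] $\cP$ is hyperelliptic;
\item[ii)] $\cP$ is the even component of $\POM(2,\dots,2)$;
\item[iii)] at least $g$ of the $k_i$ are equal to $1$.
\end{itemize}
In every other case $\cP$ is of general type.
\end{theorem}

General type passes to finite covers, so the last assertion also holds with labelled zeros. For the strata which dominate $\M_g$, whose Kodaira dimension was the problem posed in \cite{Gen}, the bound on the genus can be removed.

\begin{theorem}\label{thm:dominant}
Let $g\geq4$ and let $\cP$ be a component which dominates $\M_g$ and has at most $g-1$ simple zeros. Then every irreducible component of a very general fibre of $\cP\to\M_g$ is of general type. Hence $\cP$ is of general type whenever $\M_g$ is, in particular for $g=19,20$ and $g\geq22$.
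\end{theorem}

It is natural to expect that Theorem~\ref{thm:main} holds whenever $\M_g$ is of general type. We do not prove this: the components with $n\leq g-2$ and $g\leq30$ are not covered here.

\subsection{Degrees on moving curves.}

Theorem~\ref{thm:dominant} follows from Ueno's theorem on subvarieties of Abelian varieties (see Section~\ref{sec:dominant}). For $n\leq g-2$ we estimate the canonical degree of a moving curve in an arbitrary smooth projective model of $\cP$. In Section~\ref{sec:degree} we bound this degree from below by invariants of the associated fibred surface. The main term is a version of the canonical class formula of Costantini, M\"oller and Zachhuber (\cite{CMZ}). Automorphisms and collisions of zeros of the same order are controlled by a single local inequality (see Lemma~\ref{lem:local}), in the spirit of the Reid--Tai computations of \cite{HM} and \cite{CCM}.

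In Section~\ref{sec:ineq} we prove inequalities between these invariants. The idea of combining a Brill--Noether divisor with generalised Weierstrass divisors twisted along the boundary is due to \cite{CCM}, and was carried over to the even minimal strata in \cite{BCM}. To these we add the inequality given by Xiao's method (\cite{Xiao}, \cite{BS}) for the linear systems residual to a part of $\divi\omega$. Section~\ref{sec:final} combines all of them with the Hodge index theorem.

\section{The Strata which Dominate $\M_g$.}\label{sec:dominant}

This section collects the properties of the general point of a stratum that we need, and then proves Theorem~\ref{thm:dominant}.

\paragraph{Background on the general point.}
We use the following known results.

\begin{theorem}\label{thm:known}
Let $g\geq4$ and let $(X,\omega)$ be a general point of a non-hyperelliptic component $\cP$.
\begin{itemize}
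\item[i)] {\rm(\cite[Theorem~1.3]{Gen})} If $n\leq g-2$, then $\cP\to\M_g$ is generically finite onto its image. This map is dominant if and only if $n\geq g-1$ and $\cP$ is not even.
\item[ii)] {\rm(\cite[Theorems~1.1, 1.2 and Corollary~3.3]{Bud2})} For $r\geq1$ and $g-d+r\geq1$, the locus $W^r_d(X)$ has dimension $g-(r+1)(g-d+r)$, and is empty if this number is negative.
\item[iii)] {\rm(\cite[Theorem~2.1]{Bul})} If $n=1$, the Weierstrass gaps at the zero of $\omega$ are $1,\dots,g-1,2g-1$ in the odd case and $1,\dots,g-2,g,2g-1$ in the even case.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:general}
With the same hypotheses, let $0\leq D\leq\divi\omega$.
\begin{itemize}
\item[i)] If $\cP$ is not even, then $h^0(D)=1$ for $\deg D\leq g-1$, and $|K_X-D|$ has no base point for $\deg D\leq g-2$.
\item[ii)] If $\cP$ is even, then $h^0(D)=1$ for $\deg D\leq g-2$, and $h^0(\frac12\divi\omega)=2$.
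\end{itemize}
\end{lemma}

\begin{proof}
Breaking up a zero preserves the parity (\cite{KZ}). So the closure of $\cP$ contains the odd minimal stratum in the first case and the even one in the second. There $D$ specialises to a multiple of the zero, and the assertions follow from Theorem~\ref{thm:known}~iii) by semicontinuity.
\end{proof}

\paragraph{The uniruled components.}
Let $Z^{(k)}$ be the reduced divisor of the zeros of order $k$. If $\deg Z^{(1)}\geq g$, then $h^0(Z^{(1)})\geq2$ by Riemann--Roch, because $K_X-Z^{(1)}$ is effective. Moving $Z^{(1)}$ in a pencil gives a rational curve through $(X,\omega)$. In the even component of $\POM(2,\dots,2)$ we move $Z^{(2)}$ instead. The hyperelliptic components are dominated by spaces of configurations of points on $\PP^1$. This proves the first part of Theorem~\ref{thm:main}, which is essentially contained in \cite{Gen}.

\paragraph{The fibres of the forgetful map.}

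\begin{proof}[Proof of Theorem~\ref{thm:dominant}]
Let $X$ be very general, so that its Jacobian $J$ is simple, and let $P$ be an irreducible component of the fibre above $X$. Each $Z^{(k)}$ has degree $d_k\leq g-1$, so $h^0(Z^{(k)})=1$ at a general point of $P$ by Lemma~\ref{lem:general}. Hence the map
\[
P\to\prod_k{\rm Pic}^{d_k}(X),\qquad \omega\mapsto\big(\cO_X(Z^{(k)})\big)_k,
\]
is birational onto its image. Let $P'$ be the closure of this image.

A nonzero Abelian subvariety of a power of $J$ surjects onto one of the factors. The projection of $P'$ to each factor lies in the proper subvariety $W^0_{d_k}(X)$. So the group of translations preserving $P'$ is finite, and $P'$ is of general type by Ueno's theorem \cite[Theorem~10.9]{Ueno}.

If $\M_g$ is of general type, so is the base of the Stein factorisation of a projective model of $\cP\to\M_g$. A fibre space whose base and very general fibre are of general type is of general type by \cite{Vie}.
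\end{proof}

It remains to treat the components with few zeros. \emph{From now on $g\geq31$, we set $N=2g-2$, and $\cP$ is a non-hyperelliptic component with $n\leq g-2$.}

\section{The Canonical Degree of a Moving Curve.}\label{sec:degree}

We first reduce Theorem~\ref{thm:main} to an inequality on curves. We then compute the order of a volume form along the boundary, and deduce the main result of this section, Proposition~\ref{prop:degree}.

\paragraph{Test curves.}
A \emph{model} is a smooth projective variety $Y$ birational to $\cP$ on which the map to the coarse space of $\Mb_g$ is a morphism. The Hodge class $\lambda$ is semiample on $Y$, and it is big by Theorem~\ref{thm:known}~i). A \emph{test curve} is a general complete intersection curve $T$ of very ample divisors in a model.

\begin{lemma}\label{lem:criterion}
Suppose that there is $\eps_0>0$ such that $K_Y\cdot T\geq\eps_0\,\lambda\cdot T$ for every test curve in every model. Then $\cP$ is of general type.
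\end{lemma}

\begin{proof}
Fix a model $Y$ of dimension $d$ and a rational $s>0$ such that $K_Y+s\lambda$ is big. By \cite{BCHM} this class has an ample model $Y\dashrightarrow Y'$, which is a birational contraction. Let $\widetilde Y$ be a common resolution and $L$ the pull-back of the ample class of $Y'$. Then $K_{\widetilde Y}+s\lambda-L$ is exceptional over $Y'$, and $L$ is a limit of ample classes. The hypothesis and the Khovanskii--Teissier inequality give
\[
L^d=(K_{\widetilde Y}+s\lambda)L^{d-1}\geq\eps_0\lambda L^{d-1}\geq\eps_0(\lambda^d)^{1/d}(L^d)^{1-1/d}.
\]
Thus $\vol(K_Y+s\lambda)=L^d\geq\eps_0^d\lambda^d$ whenever this volume is positive. The volume is continuous in $s$ and positive for large $s$, so $\vol(K_Y)>0$.
\end{proof}

We now fix a test curve $T\subset Y$. An automorphism of the general point of $\cP$ acts on period coordinates by a scalar, hence by $\pm1$. It is trivial because the general curve is not hyperelliptic. So there is a divisor $\partial\subset Y$ whose complement is an open subset of $\cP$ without orbifold points, carrying a family of differentials $\omega$ that represents the tautological line. The curve $T$ meets $\partial$ transversally at general points of its components.

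\paragraph{Limit differentials along a test curve.}
Let $p\in T\cap\partial$ and let $t$ be a local equation of $\partial$. After extracting a root of $t$, the family of curves marked by the zeros has a stable extension near $p$. The standard generator of the Galois group induces an automorphism $\sigma$ of the special fibre, which may permute zeros of the same order.

Let $\widehat\Gamma$ be the dual graph of this fibre. An edge has \emph{length} $\ell\in\QQ_{>0}$ if the node has equation $ww'=t^\ell$. The \emph{level} of a vertex $v$ is the rational number $h(v)$ such that $t^{-h(v)}\omega$ has a nonzero limit $\omega_v$ on the component $X_v$; these are the scalings of \cite[Section~3]{Gen}. At a node joining $v$ to $v'$, the form $\omega_v$ has order $-1+(h(v')-h(v))/\ell$. The edge is \emph{horizontal} if $h(v)=h(v')$ and \emph{vertical} otherwise. Galois invariance gives the following two rules:
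\begin{equation}\label{eq:integral}
\begin{split}
&\text{if $\sigma^j$ is the identity on $X_v$, then $jh(v)\in\ZZ$;}\\
&\text{if $\sigma^j$ is the identity on both branches of a node, then $j\ell\in\ZZ$.}
\end{split}
\end{equation}

A \emph{tail} is a maximal connected subcurve of arithmetic genus zero attached by one node. The level increases along a tail, away from this node. We contract each tail to a marked point. Then we insert a rational component at the midpoint of every edge which is reversed by a power of $\sigma$; such an edge is horizontal. We call the resulting pointed curve the \emph{core} and denote its dual graph by $\Gamma$. The rules \eqref{eq:integral} still hold for it.

Let $\delta_p$, $\dv_p$ and $\dsep_p$ be the total lengths of all edges, of the vertical edges and of the separating edges of $\Gamma$. Let $\Gamma_{\leq s}$ and $\Gamma_{<s}$ be the subgraphs spanned by the vertices of level $\leq s$ and $<s$, and set
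\[
\xi_p=\min h,\qquad\gamma_p=\int_{\xi_p}^\infty\big(\#\pi_0(\Gamma_{\leq s})-1\big)\,ds.
\]
These two numbers do not change if $\Gamma$ is replaced by $\widehat\Gamma$. For an edge lying in a tail or attaching a tail, let $i_k$ be the number of zeros of order $k$ beyond it. Summing over these edges, we set
\[
r_p=\sum\ell\cdot\Big(\sum_ki_k-1+\sum_k\binom{i_k}2\Big).
\]
Finally, let $\eta_p=1$ if $\sigma^2$ is the identity on the core and the unpointed stable curve lies in the closure $\overline{\mathcal H}_g$ of the hyperelliptic locus. Otherwise let $\eta_p=0$.

\paragraph{The period volume form.}
Let $X$ be a nearby smooth fibre and $Z$ its set of zeros. Let $X_{\geq s}\subset X$ be the union of the thick parts of level $\geq s$ and of the necks between them. The images $\widehat H_{\geq s}$ of the groups $H_1(X_{\geq s},Z\cap X_{\geq s};\QQ)$ form a monodromy invariant filtration of $\widehat H=H_1(X,Z;\QQ)$. We denote its graded pieces by $\widehat H_s$.

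Every component of $X_{\geq s}$ contains a zero. Indeed, at a vertex of maximal level all nodes are poles of $\omega_v$, while $2g_v-2+n_v>0$; here $g_v$ is the genus and $n_v$ the number of special points. The exact sequence of the triple $(X,X_{\geq s}\cup Z,Z)$ therefore gives
\begin{equation}\label{eq:euler}
[\widehat H_{\geq s}]=-\chi(X_{\geq s}\setminus Z)+1-[\QQ^{\pi_0(\widehat\Gamma_{<s})}]
\end{equation}
as virtual representations of the monodromy.

Collapsing the discs which correspond to the tails gives a quotient $H$ of $\widehat H$ containing $H_1(X;\QQ)$. It is filtered in the same way by the levels of the core, and $H_s$ is a quotient of $\widehat H_s$. For a vertex $v$ of $\Gamma$, let $X_v^\circ$ be the component with its special points removed. Let $\Xi_v$ be the virtual representation $[H_1]-[H_0]$ of the union of the components in the $\sigma$-orbit of $X_v^\circ$. No neck of the core is reversed, so necks have zero equivariant Euler characteristic. Applying \eqref{eq:euler} to the core, we obtain
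\begin{equation}\label{eq:graded}
[H_s]=\sum_{\text{orbits of level }s}\Xi_v+[\QQ^{\pi_0(\Gamma_{\leq s})}]-[\QQ^{\pi_0(\Gamma_{<s})}].
\end{equation}

We say that an eigenvalue $e^{2\pi i\theta}$ occurring at level $s$ \emph{costs} the fractional part $\{\theta-s\}$. Let $A_p$ be the total cost of the eigenvalues on all the $H_s$, counted with multiplicity.

Let $x_1,\dots,x_m$ be the periods of $\omega$ on an integral basis of $\widehat H$. The form
\[
\nu=\sum_j(-1)^jx_j\,dx_1\wedge\dots\wedge\widehat{dx_j}\wedge\dots\wedge dx_m
\]
is a nowhere vanishing form of top degree on $Y\setminus\partial$, well defined up to sign.

\begin{lemma}\label{lem:order}
The form $\nu^{2}$ is meromorphic on $Y$. The order of $\nu$ along the component of $\partial$ through $p$ is
\[
\ord_p\nu=\sum_{v\in\widehat\Gamma}h(v)(2g_v-2+n_v)+\xi_p-\gamma_p+a_p-1,\qquad\text{with }a_p\geq A_p.
\]
If $\widehat\Gamma$ has no edge and $\sigma$ is the identity, then $a_p\geq1$.
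\end{lemma}

\begin{proof}
The period of a class in $\widehat H_{\geq s}$ is $O(|t|^s\,|\log|t||)$ on sectors, uniformly near $p$. Choose a basis of $\widehat H\otimes\mathbb C$ adapted to the filtration and made of generalised eigenvectors. The period of a vector of level $s$ and eigenvalue $e^{2\pi i\theta}$ is then $t^{s+\{\theta-s\}}$ times a polynomial in $\log t$ with holomorphic coefficients. The same holds for its differential, written in a frame containing $dt/t$. Hence $\nu^2$ is meromorphic and
\[
\ord_p\nu+1\geq\sum_ss\dim\widehat H_s+A_p.
\]
By \eqref{eq:euler} and summation by parts, $\sum s\dim\widehat H_s=\sum h(v)(2g_v-2+n_v)+\xi_p-\gamma_p$. In the last case of the statement the periods of $t^{-\xi_p}\omega$ are holomorphic, so $\ord_p\nu\geq m\xi_p$.
\end{proof}

\paragraph{A local inequality.}
The next lemma compensates for the term $-1$ in Lemma~\ref{lem:order}. It uses only half of the length of the vertical edges, since we need the other half in Section~\ref{sec:final}.

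\begin{lemma}\label{lem:local}
For every $p\in T\cap\partial$ we have
\[
a_p+r_p+\delta_p-\tfrac12\dv_p+\tfrac72\dsep_p+\eta_p\geq1.
\]
\end{lemma}

\begin{proof}
We drop the index $p$ and assume $A<1$. Note that $\delta-\frac12\dv\geq\frac12\delta$. Let $e$ be the order of $\sigma$ on the core. All edges of $\Gamma$ have length at least $1/e$.

\smallskip
\emph{Step 1: the eigenvalues.} At any level, a coset of the group $\mu_j$ of $j$-th roots of unity costs at least $(j-1)/2$. The set of primitive $j$-th roots costs at least $\frac13$ for $j=3,6$, and at least $\frac12$ for $j=4$.

For $j=5$ and $j\geq7$ this set costs at least $1$. Indeed, if $4\mid j$ it contains two cosets of $\mu_2$. If $j$ is odd, the exponents $\pm\frac1j$ and $\frac{j\pm1}{2j}$ form two pairs of points at distance $\frac{j-1}{2j}$ in $\mathbb R/\ZZ$. Each pair costs at least this distance plus twice its smaller cost, and the two smaller costs differ by at least $\frac1j$. The case of twice an odd number follows by translating by $\frac12$.

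Since $H_s$ is defined over $\QQ$, all eigenvalues have order $1,2,3,4$ or $6$. If a power of the monodromy is unipotent on $H$, the same power of $\sigma$ fixes the marked points of the core and is trivial on the unpointed stable curve (\cite[Theorem~1.13]{DM}). It is then trivial on the core. Therefore $e$ is the least common multiple of the orders of the eigenvalues. So $e\mid12$; moreover $A\geq\frac13$ if $e=6$, and $A\geq\frac56$ if $e=12$.

\smallskip
\emph{Step 2: three easy cases.} If $\Gamma$ has a separating edge, the left hand side is at least $A+4/e\geq1$.

Suppose that an inserted vertex has an orbit of size $j\geq2$. Then $2j\mid e$, and there are $2j$ horizontal edges. The left hand side is again at least $A+4/e$. We may thus assume that there is no separating edge and that the inserted vertices are fixed by $\sigma$.

Suppose that $e=1$. If there is a tail, let $j$ be the order of $\sigma$ on its first component. The attaching edge has length at least $1/j$. There are at least two zeros beyond it, and at least $j$ of the same order, because this component has a free orbit of special points. Hence $r\geq1$. If there is no tail, we use that $\delta$ is an integer. The case $\delta\geq2$ is clear. If $\delta=1$, the only edge is a loop, so it is horizontal. If $\delta=0$, then $a\geq1$ by Lemma~\ref{lem:order}. From now on $e\geq2$.

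\smallskip
\emph{Step 3: the contribution of a vertex.} We claim that each component of each $\Gamma_{\leq s}$ is invariant under $\sigma$. Otherwise, lowering $s$, we find a non-invariant component all of whose vertices have level $s$. The corresponding subcurve carries a nonzero stable differential, so it has positive arithmetic genus. The homology of the corresponding subsurface and of its translates, modulo the radical of the intersection form, is a subquotient of $H_s$. Its eigenvalues contain two cosets of some $\mu_j$ with $j\geq2$, which contradicts $A<1$. So the last two terms of \eqref{eq:graded} are trivial representations.

Next, every eigenvalue other than $1$ has nonnegative multiplicity in $\Xi_v$. This is clear if $v$ is fixed. Otherwise it suffices to find a nonzero vector of $H_1(X_v^\circ)$ invariant under the stabiliser of $v$. Such a vector exists unless the special points form a single orbit. In that case they are all nodes, and $\omega_v$ has the same order at each of them. This order is nonnegative, as $v$ is not an inserted vertex. Then $\{v\}$ is a component of $\Gamma_{\leq h(v)}$, contradicting the claim.

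Thus the eigenvalues other than $1$ of the $\Xi_v$ occur in $H_{h(v)}$, and their costs add up over the orbits. Let $o_v$ be the order of $\sigma$ on the orbit of $X_v$, and call $v$ \emph{trivial} if $o_v=1$. By Riemann--Hurwitz, $\Xi_v$ is $m_v\geq1$ times the regular representation of $\ZZ/o_v$, minus the permutation representation on the points of the orbit of $X_v^\circ$ with nontrivial stabiliser. So $\dim\Xi_v\leq o_vm_v$, and the primitive $o_v$-th roots of unity have multiplicity $m_v$.

The value $o_v=6$ is impossible. If $\Xi_v$ contained $-1$ or the primitive cube roots, it would contain a coset of $\mu_3$ or two cosets of $\mu_2$. Hence $\Xi_v=m_v(\zeta+\bar\zeta)+m'$, where $\zeta=e^{i\pi/3}$ and $m'\geq-1$. The trace $m_v+m'$ is nonpositive by the Lefschetz formula, so $\dim\Xi_v=1$. Then $X_v^\circ$ is a once-punctured torus, and its puncture is a separating node.

Therefore $o=\max o_v$ is $2$, $3$ or $4$, and $A\geq1-2/o$. A pair of non-real conjugate eigenvalues costs $1$ at a level in $\frac12\ZZ$. By \eqref{eq:integral}, a vertex thus has $o_v=3$ or $4$ exactly when its level has denominator $3$ or $4$ respectively. We record the following costs.
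\begin{itemize}
\item[(a)] A nontrivial vertex of integral level has $o_v=2$ and costs $m_v/2$.
\item[(b)] The eigenvalue $1$ costs $\frac12$ at a level of denominator $2$.
\item[(c)] The eigenvalue $1$ does not occur at a level of denominator $3$, since $\mu_3$ costs at least $1$.
\item[(d)] At a level of denominator $4$, each real eigenvalue costs at least $\frac14$, in addition to the cost $\frac12$ of the pair $\pm i$.
\end{itemize}

\smallskip
\emph{Step 4: there is a trivial vertex.} A trivial vertex meets at least two edges which are not loops. An edge with one trivial end has length at least $1/o$, and an edge with two has length at least $1\geq2/o$. So if there are two trivial vertices, then $\delta\geq4/o$ and $A+\delta/2\geq1$.

If $v_0$ is the only trivial vertex, then $\delta\geq2/o$ and it suffices to prove $A\geq1-1/o$. If another vertex has integral level, then (a) gives $A\geq\frac12+1-2/o\geq1-1/o$. Otherwise, take an edge from $v_0$ to a vertex $v_1\neq v_0$. Its vanishing cycle is nonzero and invariant. If $h(v_1)>h(v_0)$, this cycle lies in $H_{>h(v_0)}$. If $h(v_1)<h(v_0)$, intersection with it is a nonzero invariant linear form vanishing on $H_{\geq h(v_0)}$. In both cases the eigenvalue $1$ occurs at a non-integral level, and (b), (c), (d) give $A\geq1-1/o$.

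\smallskip
\emph{Step 5: there is no trivial vertex.} The dimensions of the $\Xi_v$ add up to more than $2g-2$. Suppose first that some vertex $v$ has integral level. By (a) we have $m_v=1$ and $o\neq4$. In particular there is another vertex, so $\delta\geq2/e$. Either $e=2$ and $A\geq\frac12$, or $e=6$ and $A\geq\frac56$. In both cases $A+\delta/2\geq1$.

Suppose now that no level is integral. The eigenvalue $1$ has even multiplicity on the symplectic space $H_1(X;\QQ)$, so by (b), (c), (d) it does not occur there. In particular no edge is fixed by $\sigma$. If $e=2$, then $\sigma$ is an involution of the stable curve with finitely many fixed points and a quotient of arithmetic genus zero, so $\eta=1$.

Let $e>2$. An edge from a vertex with $o_v=3$ to a vertex with $o_v\neq3$ would be fixed. The orbits with $o_v=3$ have $\sum\dim\Xi_v\leq6$, so by connectedness there are none. Hence $e=4$, and exactly one orbit has $o_v=4$, with $\dim\Xi_v\leq4$. If there are at least four edges, then $A+\delta/2\geq\frac12+\frac12$. Otherwise $\Gamma$ consists of $v$ and one other vertex, joined by two edges which $\sigma$ exchanges. Then $-1$ is an eigenvalue on $H_1(X_v^\circ)$, and (d) gives $A+\delta/2\geq\frac34+\frac14$.
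\end{proof}

\paragraph{The fibred surface.}
Choose a finite cover $B\to T$ over which the family has semistable reduction and the zeros become sections $z_1,\dots,z_n$. Let $f:\mathscr X\to B$ be the relatively minimal regular model; the sections may meet. Its relative canonical class $K$ is nef. \emph{All degrees, lengths and intersection numbers attached to $f$ are divided by $\deg(B/T)$.} We write $F$ for the class of the preimage of a point of $T$, so that $KF=N$.

We set $\kappa=K^2$ and $\lambda=\deg f_*\cO(K)=\lambda\cdot T$. The symbols $\delta,\dv,\dsep,\xi,\gamma,\eta$ denote the sums over $p$ of the local numbers. The dual graphs of the fibres of $f$ have the same underlying metric graphs as the cores, so $12\lambda=\kappa+\delta$. The differential $\omega$ gives a numerical equivalence
\begin{equation}\label{eq:div}
K\equiv\xi F+G,\qquad G=\sum k_iz_i+V,
\end{equation}
where $V=\sum V_CC$ is effective, is supported on fibres and contains no whole fibre. We put
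\[
x=\xi-\gamma\leq\xi,\qquad\Delta=\tfrac72\dsep+\eta,\qquad\Sigma(Z)=\tfrac12Z(K-Z),\qquad\Sigma=\sum_k\Sigma(Z^{(k)}).
\]

\begin{prop}\label{prop:degree}
We have $K_Y\cdot T\geq\cE-\Delta$, where
\[
\cE=2\kappa-12\lambda+x+\Sigma+\tfrac12\dv.
\]
\end{prop}

\begin{proof}
Let $K^{\log}$ be the relative log canonical class of the stable pointed model. It has degree zero on the marked sections. Intersecting it with the divisor of $\omega$ gives $(K^{\log})^2=\sum_p\sum_vh(v)(2g_v-2+n_v)$.

The tails are obtained from $\mathscr X$ by separating the sections. Blowing up a point through which $i$ sections pass lowers $(K+\sum z_j)^2$ by $(i-1)^2$, and accounts for $\binom i2$ intersections of sections. Since $z_j^2=-Kz_j$, we obtain
\[
(K^{\log})^2=\kappa+\sum_jKz_j+\sum\ell\Big(\sum_ki_k-1\Big),\qquad
\Sigma=\sum_jKz_j-\sum\ell\sum_k\binom{i_k}2,
\]
where the unlabelled sums run over the edges used to define the $r_p$. By Lemma~\ref{lem:order},
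\[
K_Y\cdot T=\sum_p\ord_p\nu=\kappa+\Sigma+x+\sum_p(a_p+r_p-1).
\]
Now apply Lemma~\ref{lem:local} and substitute $\delta=12\lambda-\kappa$.
\end{proof}

\section{Inequalities for Families of Differentials.}\label{sec:ineq}

We now prove two kinds of inequalities for $f$. The first one only uses the Brill--Noether generality of the general fibre. The others come from the subdivisors of $G$.

\paragraph{The slope.}

\begin{prop}\label{prop:slope}
We have $\kappa\geq\frac{28}5\lambda+\Delta$.
\end{prop}

When $g+1$ is prime there is no Brill--Noether divisor in genus $g$. We then glue two points, as Logan does in \cite{Log}. Their choice is modelled on Zhang's inequality for successive minima (\cite{Zh}).

\begin{proof}
Suppose first that $g+1$ is composite. By \cite[Theorem~1]{EH}, there is an effective $\QQ$-divisor $\cD$ on $\Mb_g$, supported on the closure of a locus of curves with a linear series of Brill--Noether number $-1$, whose class is
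\[
s\lambda-\delta_0-\sum_{i\geq1}\frac{6i(g-i)}{g+1}\delta_i,\qquad s=6+\frac{12}{g+1}.
\]
It does not contain the general fibre of $f$, by Theorem~\ref{thm:known}~ii).

Let $m$ be the multiplicity of $\cD$ along the smooth substack $\overline{\mathcal H}_g$. General pencils of curves of type $(2,g+1)$ on $\PP^1\times\PP^1$ cover a dense subset of $\overline{\mathcal H}_g$ and have $\lambda=g$ and $\delta=\delta_0=8g+4$. The total space of such a pencil is a double cover of $\PP^1\times\PP^1$ branched in bidegree $(2g+2,2)$. Along the pencil, the conormal bundle of $\overline{\mathcal H}_g$ is the bundle of anti-invariant quadratic differentials. This is the direct image of $\cO(g-3,1)$, that is $\cO(1)^{g-2}$. After clearing denominators, the leading term of the equation of $\cD$ is a nonzero section of $\cO(\cD)$ tensored with the $m$-th symmetric power of the conormal bundle. Hence $m\geq(8-s)g+4$.

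At a point with $\eta_p=1$ stable reduction is achieved over $\sqrt t$, so the ideal of $\overline{\mathcal H}_g$ has order at least $\frac12$. Thus $\cD$ has degree at least $m\eta/2\geq2\eta$ on our family. Since $12-s\geq\frac{45}8$ and the coefficients of the $\delta_i$ with $i\geq1$ exceed $\frac92$, the proposition follows.

Suppose now that $g+1$ is prime, so that $g\geq36$ is even. The general fibre $X$ has finitely many pencils of degree $g/2+1$ and none of smaller degree. So for \emph{every} point $p_1\in X$ there are only finitely many $p_2$ such that $X/(p_1\sim p_2)$ lies in the divisor of $(g/2+1)$-gonal curves of $\Mb_{g+1}$ (see \cite{HM}). We pull back this divisor to $\Mb_{g,2}$, and remove from it the boundary divisors $\delta_{i:1}$ whose node separates the two points. This gives an effective $\QQ$-divisor
\[
\cD\sim s\lambda+\psi_1+\psi_2-\delta_0-\sum_{i=1}^gb_i\delta_{i:\emptyset}-\sum_{i=1}^{g-1}b_i'\delta_{i:1},
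\]
with $s=6+\frac{12}{g+2}$ and $b_i=\frac{6i(g+1-i)}{g+2}$. By symmetry $b'_i=b'_{g-i}$. For $i\leq g/2$, moving the first point along the component of genus $i$ gives curves which cover $\delta_{i:1}$. They have $\psi_1=2i-1$, $\delta_{i:\emptyset}=1$ and $\delta_{i:1}=-1$, and degree zero on the other classes. Hence $b'_i\geq b_i-2i+1$. All the $b_i$ and $b'_i$ are therefore larger than $4.6$.

The preimage of $\overline{\mathcal H}_g$ in $\Mb_{g,2}$ is an integral local complete intersection. The argument above, with two base points of the pencil as sections, shows that $\cD$ has multiplicity at least $(8-s)g+2\geq4$ along it. Let $p_1,p_2$ be multisections of $f$, turned into distinct sections by a base change, such that the resulting family is not contained in $\cD$. Since $\psi_j=Kp_j+p_1p_2$ and $\delta_{g:\emptyset}=p_1p_2$, we get
\[
2\eta\leq s\lambda-\delta-3.6\,\dsep+Kp_1+Kp_2.
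\]

Let $\mu$ be the infimum of $Kp/Fp$ over all multisections $p$, and choose $p_1$ with this ratio close to $\mu$. The class $K-\mu F$ is nef. Take for $p_2$ a general member of a large multiple of a nearby ample class. Its ratio is close to $\kappa/N-\mu$, and the family is not contained in $\cD$. In the limit,
\[
\Big(1+\frac1N\Big)\kappa\geq\frac{6g}{g+2}\lambda+3.6\,\dsep+2\eta.
\]
This implies the proposition, because $N\geq70$ and $\frac{70}{71}\cdot\frac{216}{38}>\frac{28}5$.
\end{proof}

\paragraph{Subdivisors of the differential.}
Let $\alpha_i$ be integers with $0\leq\alpha_i\leq k_i$, and let $\theta\in[0,1]$. For $y\in[0,1)$ we set
\[
D=\sum\alpha_iz_i+\sum_C\lfloor\theta V_C+y\rfloor C,\qquad L=K-D,\qquad\cF=f_*\cO(L).
\]
Then $0\leq D\leq G$. We write $\EE$ for the average over $y$, and put
\[
Q=G-2\,\EE D=\sum(k_i-2\alpha_i)z_i+(1-2\theta)V,\qquad q=QF,\qquad u=8\lambda-\kappa.
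\]

\begin{lemma}\label{lem:RR}
Suppose that $h^0(D)=1$ on the general fibre. Then
\[
8\,\EE\deg\cF\geq u+Q^2+2q\xi-\dv+8\theta\gamma.
\]
If $q=0$, the term $8\theta\gamma$ can be replaced by $8\gamma$.
\end{lemma}

\begin{proof}
Since $D$ contains no fibre, $f_*\cO(D)=\cO_B$. By relative duality, $R^1f_*\cO(L)$ is the sum of $\cO_B$ and of a torsion sheaf $\mathcal T$, which is dual to the torsion of $R^1f_*\cO(D)$. Riemann--Roch gives
\begin{equation}\label{eq:RR}
\deg\cF=\lambda-\tfrac12DL+{\rm length}\,\mathcal T.
\end{equation}
For a divisor supported on fibres, minus its square is the sum over the nodes of the squared differences of the coefficients on the two branches. For $D$ this difference is zero at a node of a horizontal edge. At any other node it takes at most two consecutive integer values as $y$ varies, so its variance is at most $\frac14$. Using \eqref{eq:div} we get
\[
4\,\EE(DL)\leq\kappa-(Q+\xi F)^2+\dv=\kappa-Q^2-2q\xi+\dv.
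\]

It remains to bound the length of $\mathcal T$. Let $t$ be a coordinate at a point of $B$. The torsion of $R^1f_*\cO(D)$ at this point is the space of sections of $\cO(D)[t^{-1}]/\cO(D)$, modulo the Laurent polynomials in $t$. The support of the section $t^{-i}$ is the union of the components whose coefficient in $D$ is less than $i$. So each connected component $U$ of this support gives a section $t^{-i}1_U$. These sections span a subspace $J_D$ of the torsion. Its dimension is the sum, over $i\geq1$, of the number of such components minus one.

Let $c_j$ be the number of connected components of the union of the curves $C$ in this fibre with $V_C<j$. The contribution of the fibre to $\gamma$ is $\sum_{j\geq1}(c_j-1)$. The dimension of $J_D$ is the part of this sum over the $j$ with $\lfloor\theta j+y\rfloor>\lfloor\theta(j-1)+y\rfloor$. Each $j$ satisfies this condition with probability $\theta$, which proves the first claim.

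If $q=0$, then $h^0(G-D)=1$ on the general fibre as well. We identify $\cO(L)$ with $\cO(G-D)$ near the fibre, using $\omega$ rescaled so that its divisor is $G$. This gives a subspace $J_{G-D}\subset\mathcal T$, whose dimension is the complementary part of the sum. So it suffices to show that $J_D$ and $J_{G-D}$ are orthogonal. Let $\chi_U$ be a smooth function equal to $1$ near $U$ and supported in a small neighbourhood of $U$. In Dolbeault terms, the pairing of $t^{-i}1_U$ with $t^{-j}1_{U'}$ is, up to a constant, the residue of
\[
t^{-i-j}\Big(\int_{f^{-1}(t)}\chi_U\,d\chi_{U'}\wedge\omega\Big)dt.
\]
Both $U$ and $U'$ are components of sublevel sets of the coefficients of $V$, so they are nested or disjoint. We can therefore choose the functions so that $\chi_U$ is constant on the support of $d\chi_{U'}$. The integral then vanishes by Stokes' theorem.
\end{proof}

\begin{prop}\label{prop:W}
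Suppose that $\cP$ is not even. If $q=0$, then
\begin{equation}\label{eq:W}
u\leq-Q^2+\dv+8x.
\end{equation}
If $\theta=\frac12$ and $q\geq2$, then with $\tau=(q+2)/(N-2)$ we have
\begin{equation}\label{eq:X}
u\leq-Q^2+\dv+4x+\tau\,(2\kappa-8\lambda+2QK+4\xi).
\end{equation}
\end{prop}

\begin{proof}
Lemma~\ref{lem:RR} applies by Lemma~\ref{lem:general}. If $q=0$, then $f_*\cO(G-D)=\cO_B$, so $\deg\cF=\xi$. This gives \eqref{eq:W}.

Let $q\geq2$. On the general fibre, $L$ is base point free, with $\rho=1+q/2$ sections and degree $d=g-2+\rho$. By Theorem~\ref{thm:known}~ii), the moving part of a subspace of $\rho'<\rho$ sections has degree at least
\[
(\rho'-1)(1+g/\rho')\geq(\rho'-1)\frac d{\rho-1}.
\]

We apply Xiao's method as in \cite[Section~3.2]{BS}. Let $\cF_1\subset\dots\subset\cF_l=\cF$ be the Harder--Narasimhan filtration, with ranks $\rho_i$ and successive slopes $\mu_1>\dots>\mu_l$. On a blow-up of $\mathscr X$, let $P_i$ be the moving part of $\cF_i$, of degree $d_i$ on the fibres. The classes $P_i-\mu_iF$ are nef and the $P_{i+1}-P_i$ are effective (\cite{Xiao}). Hence $\Pi=(P_l-\mu_lF)^2$ satisfies
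\[
\Pi\geq\sum_{i<l}(d_i+d_{i+1})(\mu_i-\mu_{i+1})\qquad\text{and}\qquad\Pi\geq d(\mu_1-\mu_l).
\]
We have $d_i+d_{i+1}\geq(2\rho_i-1)d/(\rho-1)$. Adding $\rho-1$ times the first inequality to the second gives $\rho\Pi\geq2d(\deg\cF-\rho\mu_l)$, that is $\rho P_l^2\geq2d\deg\cF$.

Let $R$ be the fixed divisor of $\cF$ on $\mathscr X$. It is supported on fibres and $D+R\leq G$, so \eqref{eq:RR} applies to $D+R$. Since $K$ is nef,
\[
P_l^2\leq(L-R)^2\leq2\deg\cF-2\lambda+(L-R)K\leq2\deg\cF-2\lambda+LK.
\]
As $\rho/(d-\rho)=\tau$, we conclude that $2\deg\cF\leq\tau(LK-2\lambda)$. Finally $2\,\EE(LK)=\kappa+QK+N\xi$ and $2\tau N-2q=4+4\tau$, so Lemma~\ref{lem:RR} gives \eqref{eq:X}.
\end{proof}

\begin{prop}\label{prop:even}
Suppose that $\cP$ is even, and let $z$ be one of the sections $z_i$. Then
\begin{equation}\label{eq:even1}
u\leq\dv-4\gamma+8(\xi+Kz).
\end{equation}
For the signature $(g-1,g-1)$, with $S=K(z_1+z_2)$, we also have
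\begin{equation}\label{eq:even2}
u\leq\dv-4\gamma+4(\xi+Kz)+\big(16\kappa-4(g-3)S\big)/N.
\end{equation}
\end{prop}

\begin{proof}
Take $\theta=\frac12$ and $Q=2z$. Lemmas~\ref{lem:general} and~\ref{lem:RR} give
\[
8\,\EE\deg\cF\geq u-4Kz+4\xi-\dv+4\gamma.
\]
The divisor $L_0=L-z$ has average $\frac12(K+\xi F)$. On the general fibre, $L$, $L_0$ and $L_0-z$ have $2$, $2$ and $1$ sections. So $\cF=f_*\cO(L_0)$, and evaluation along $z$ has a kernel of degree $\xi$. Hence $\deg\cF\leq\xi+L_0z$, which gives \eqref{eq:even1}.

For the signature $(g-1,g-1)$, the Wronskian $f^*\det\cF\to\cO(2L_0+K)$ vanishes to order at least $(g-3)/2$ along $z_1$ and $z_2$. Intersecting its divisor with $K$ gives
\[
N\deg\cF\leq2L_0K+\kappa-\tfrac{g-3}2S,
\]
and \eqref{eq:even2} follows.
\end{proof}

\section{The Strata with at most $g-2$ Zeros.}\label{sec:final}

In this section we complete the proof of Theorem~\ref{thm:main}. For each $\cP$ we establish an inequality
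\begin{equation}\label{eq:goal}
\cE\geq C_1\kappa-C_2\lambda,\qquad\text{with } C_1\geq1\text{ and }\tfrac{28}5C_1-C_2>0,
\end{equation}
where the constants depend only on $\cP$. We call $\eps_0=\frac{28}5C_1-C_2$ the \emph{margin}. Propositions~\ref{prop:degree} and~\ref{prop:slope} then give $K_Y\cdot T\geq\eps_0\lambda$, and Lemma~\ref{lem:criterion} shows that $\cP$ is of general type.

\paragraph{Preliminaries.}
We put $\eps=1/N\leq\frac1{60}$. Let $Z$ be a sum of $tN$ distinct sections $z_i$, so that $t<\frac12$, and let $S=KZ\geq0$. By the Hodge index theorem, $I(Z)=-(Z-tK)^2\geq0$. Thus
\begin{equation}\label{eq:hodge}
Z^2\leq2tS-t^2\kappa,\qquad\Sigma(Z)=\big(\tfrac12-t\big)S+\tfrac12t^2\kappa+\tfrac12I(Z)\geq0.
\end{equation}
If $Z$ and $Z'$ have no section in common, then $\Sigma(Z+Z')\leq\Sigma(Z)+\Sigma(Z')$. So we may group together several of the $Z^{(k)}$ when bounding $\Sigma$ from below.

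\paragraph{The even components.}
Choose the section $z$ with $Kz$ minimal. Intersecting \eqref{eq:div} with $K$ gives $\xi+Kz\leq\eps\kappa$.

Suppose that the signature is not $(g-1,g-1)$. We claim that $\Sigma\geq Kz$. If $Z^{(k)}$ has degree one, then $\Sigma(Z^{(k)})=KZ^{(k)}\geq Kz$. If it has degree $j$, then \eqref{eq:hodge} gives $\Sigma(Z^{(k)})\geq\frac{j(g-1-j)}{2g-2}Kz$. This is at least $Kz$ for $3\leq j\leq g-4$, and at least $\frac12Kz$ for $j=2$. If several orders occur and none occurs just once, each of them has $2\leq j\leq g-4$. If only one order occurs, then $n$ is a proper divisor of $g-1$ different from $2$. This proves the claim. Half of \eqref{eq:even1} now gives
\[
\cE\geq\tfrac32\kappa-8\lambda-3(\xi+Kz)\geq\big(\tfrac32-3\eps\big)\kappa-8\lambda.
\]

For the signature $(g-1,g-1)$ we have $\Sigma\geq Kz-2\eps S$. We use \eqref{eq:even2} with weight $w=\frac1{2(g-3)}$ and \eqref{eq:even1} with weight $\frac12-w$. The terms in $S$ cancel and we obtain
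\[
\cE\geq\big(\tfrac32-(3+12w)\eps\big)\kappa-8\lambda.
\]
In both cases \eqref{eq:goal} holds with margin at least $0.09$.

\paragraph{Notation for the other components.}
From now on $\cP$ is not even. Let $Z_1$, $Z_2$ and $Z_3$ be the sums of the simple zeros, of the zeros of even order, and of the zeros of odd order at least three. Let $n_j=t_jN$ be their degrees and $S_j=KZ_j$. Then $t_3\leq\frac13$, and \eqref{eq:div} gives
\begin{equation}\label{eq:xi}
x\leq\xi\leq\eps\,(\kappa-S_1-3S_3).
\end{equation}

The number $n'=n_1+n_3$ is even. If $n'=0$, we use half of \eqref{eq:W} with $Q=0$. This gives $\cE\geq(\frac32-3\eps)\kappa-8\lambda$, as required.

Let $n'\geq2$. We apply \eqref{eq:W} with $\theta=\frac12$ and $Q=\sum\pm z_i$, the sum running over the zeros of odd order, and average over all choices with $n'/2$ signs of each kind. The product of two different signs has mean $-1/(n'-1)$. So the mean of $-Q^2$ is
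\[
\frac{n'(S_1+S_3)+(Z_1+Z_3)^2}{n'-1}.
\]
By \eqref{eq:hodge} we get
\begin{equation}\label{eq:B}
u\leq\beta(S_1+S_3)+\dv+8x,\qquad\beta=\frac{n'}{n'-1}(1+2\eps).
\end{equation}
We have $\beta\leq1+6.43\eps$ for $n'\geq N/4$, and $\beta\leq1+5.52\eps$ for $n'\geq N/3$.

\paragraph{The strata with $t_1\geq\frac14$.}
Let $Z_*=Z_2+Z_3$, $S_*=S_2+S_3$, $t_*=t_2+t_3$ and $b_0=\frac12-t_1$. Then $t_*\leq b_0\leq\frac14$.

We take $\theta=b_0/(1-t_1)$, and $\alpha_i=1$ at the simple zeros. At the other zeros, the numbers $\theta k_i$ add up to the integer $g-1-n_1$. We round them at random to neighbouring integers $\alpha_i$, preserving this sum and the mean of each term. For instance, add one uniform random number in $[0,1)$ to all the partial sums and take integer parts. Then $q=0$ for every outcome.

The mean of $Q$ is $(t_1G-Z_1)/(1-t_1)$, and minus its square is at most $4I(Z_1)$. The variances and covariances of the $\alpha_i$ are at most $\frac14$ in absolute value. So their contribution to the mean of $-Q^2$ is at most
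\[
S_*+2\sum_{i<j,\ k_i,k_j\geq2}z_iz_j=2S_*+Z_*^2\leq\tfrac52S_*.
\]
Thus \eqref{eq:W} gives
\begin{equation}\label{eq:A}
u\leq4I(Z_1)+\tfrac52S_*+\dv+8x.
\end{equation}

We use \eqref{eq:A} and \eqref{eq:B} with the respective weights
\[
a=\min\big\{\tfrac18,\ \tfrac25(t_1-t_*)+3\eps b_0\big\},\qquad b=(1-3\eps)b_0.
\]
Then $a+b\leq\frac38$. The number $c=8(a+b)-1$ satisfies $c\geq4b_0$. Indeed, $c=8b$ if $a=\frac18$. Otherwise $a+b=\frac12-\frac35t_1-\frac25t_*$, so $c\geq0.6+1.6b_0$. Applying \eqref{eq:hodge} to $Z_1$ and $Z_*$, and then \eqref{eq:xi}, we find
\begin{align*}
\cE\geq{}&2\kappa-12\lambda+(a+b)u+\tfrac12(t_1^2+t_*^2)\kappa-c\eps\kappa\\
&+\big(\tfrac12-4a\big)I(Z_1)+(b_0+c\eps-b\beta)S_1\\
&+\big(\tfrac12-t_*-\tfrac52a\big)S_2+\big(\tfrac12-t_*+3c\eps-\tfrac52a-b\beta\big)S_3.
\end{align*}
The last four terms are nonnegative, because $b\beta\leq b_0(1+3.5\eps)$ and $\frac52a\leq t_1-t_*+7.5\eps b_0$.

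The first line has $C_1\geq1$, and since $\eps\leq\frac1{60}$ its margin is at least
\[
-\tfrac{53}{75}+\tfrac{124}{75}(a+b)+2.8\,(t_1^2+t_*^2).
\]
If $a=\frac18$, then $a+b\geq0.6-0.95t_1$, and the margin is at least $0.28-1.58t_1+2.8t_1^2>0$. Otherwise it is at least
\[
0.12+(2.8t_1^2-0.992t_1)+(2.8t_*^2-0.662t_*)\geq0.12-0.073-0.04>0,
\]
where we used $t_1\geq\frac14$. This proves \eqref{eq:goal}.

\paragraph{The strata with $t_1<\frac14$.}
In this paragraph $j$ runs over $\{1,3\}$. Let $\tau_j=(n_j+2)/(N-2)$, so that $t_j\leq\tau_j\leq t_j+2.76\eps$. Let $t=\max t_j\leq\frac13$ and $\tau=\max\tau_j$. We claim that
\begin{equation}\label{eq:C}
u\leq\sum_j(2\tau_jS_j-Z_j^2)+\dv+4x+\tau(2\kappa-8\lambda)+c_0\xi,
\end{equation}
where $c_0=4\tau$ if $n_1\neq n_3$, and $c_0=4\tau+2-\frac4{N-2}$ if $n_1=n_3$.

If $n_3>n_1$, we average \eqref{eq:X} over $Q=Z_3+Z_1$ and $Q=Z_3-Z_1$. The case $n_1>n_3$ is symmetric. If $n_1=n_3$, we average \eqref{eq:X} for $Q=Z_1+Z_3$ with \eqref{eq:W} for $Q=Z_1-Z_3$, and use $x\leq\xi$ and $\kappa\geq4\lambda$. This proves the claim.

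We use \eqref{eq:B} and \eqref{eq:C} with nonnegative weights $b$ and $w=\frac12-b$, and put $c=1+4b+wc_0$. Since $\Sigma\geq\frac12\sum_j(S_j-Z_j^2)$, the inequalities \eqref{eq:hodge} and \eqref{eq:xi} give
\begin{equation}\label{eq:last}
\cE\geq\tfrac32\kappa-8\lambda-w\tau(2\kappa-8\lambda)+b(t_1^2+t_3^2)\kappa-c\eps\kappa+\sum_j\phi_jS_j,
\end{equation}
where
\[
\phi_j=\tfrac12-t_j-b\beta-5.52w\eps+j\eps(1+4b+4wt_j).
\]

If $n'=2$, we take $b=0$. Then $\phi_j>0$ and $\tau<0.07$. So $C_1\geq1$, and the margin is at least $0.4-1.6\tau-11.2\eps(1+\tau)>0$.

If $n'\geq4$, we take
\[
b=0.15+5\eps,\qquad w=0.35-5\eps.
\]
We first check that $\phi_j\geq0$. The expression $\phi_j$ decreases with $n_j$ and increases with $n'$, so we may replace both by $\max(n_j,4)$. It is then a concave function of this number, and it suffices to check the endpoints. At $n_j=4$ we have $b\beta<0.33$, so $\phi_j>0$. At the other ends,
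\begin{align*}
\phi_1&\geq0.1-6.05\eps+15\eps^2>0&&\text{for }t_1=\tfrac14,\\
\phi_3&\geq\tfrac1{60}-1.56\eps+40\eps^2>0&&\text{for }t_3=\tfrac13.
\end{align*}
So we can drop the last sum in \eqref{eq:last}. Since $\tau<0.38$ and $c<4$, we have $C_1\geq1$.

It remains to compute the margin. Let $W=w(3.2+22.4\eps)\geq0.95$ and
\[
\Phi(t)=0.4-W(t+2.76\eps)+5.6\,bt^2-5.6\,\eps(1+4b).
\]
The function $\Phi$ decreases on $[0,\frac13]$, because $11.2\,b/3<0.88$. Expanding in $\eps$ gives
\[
\Phi(\tfrac13)\geq0.12-6.23\eps-53\eps^2>0\qquad\text{for }\eps\leq\tfrac1{60}.
\]
If $n_1\neq n_3$, the margin is at least $\Phi(t)$, so it is positive.

If $n_1=n_3$, then $t<\frac14$ and the margin is at least $\Phi(t)+5.6\,bt^2-11.2\,w\eps$. As $11.2\,w\eps<0.05$, this exceeds $\Phi(\frac13)$ by at least
\[
0.95\big(\tfrac13-t\big)+5.6\,b\big(2t^2-\tfrac19\big)-0.05.
\]
If $2t^2\geq\frac19$, this number is at least $\frac{0.95}{12}-0.05>0$. Otherwise, since $5.6\,b<1.31$, it is at least $0.12-0.95t+2.62t^2>0$.

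Hence \eqref{eq:goal} holds for every non-hyperelliptic component with $n\leq g-2$. Together with Section~\ref{sec:dominant}, this proves Theorem~\ref{thm:main}.\qed

\addcontentsline{toc}{section}{References.}
\end{document}
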